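\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,bm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\co}{\mathcal O}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Br}{\mathrm{Br}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
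\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\title{Heights of Galois-exceptional points in degenerating families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a purely Galois-theoretic criterion for a fiber of a degenerating one-parameter family to have height bounded by a power of its degree. As applications, we bound the heights of all points of the Hodge locus on non-complete curves in Shimura varieties of exceptional type, prove the Mumford--Tate conjecture for the fibers of large height in suitable families of abelian varieties, and bound the number of prime divisors of Brauer groups in suitable pencils of K3 surfaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Howard and Madapusi Pera \cite{HMP} determined the divisors of Borcherds products on integral models of orthogonal Shimura varieties, and deduced that the arithmetic special divisors are the coefficients of a modular form. Given a curve in such a Shimura variety, results of this kind govern its intersection with a special divisor as a whole. They say little about a single point of the intersection. The Zilber--Pink conjecture and the uniformity conjectures for K3 surfaces both concern single points, namely those at which the fiber acquires a new invariant. The basic arithmetic problem is to bound the height of such a point in terms of its degree.

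Two general approaches to these points are known. Cadoret and Tamagawa \cite{CT} proved that an $\ell$-adic local system on a curve, with perfect geometric monodromy Lie algebra, has only finitely many points of each degree at which the Galois image is not open. Their proof rests on the theorems of Faltings, and gives no bound for the height.

The $G$-function method of Andr\'e \cite{And89} does give heights polynomial in the degree. It was developed under degeneration hypotheses by Daw--Orr \cite{DO}, Papas \cite{Pap1}, and Urbanik \cite{Urb}, and recently without such hypotheses for curves in $\mathcal A_2$ \cite{OAI} and in $Y(1)^3$ \cite{Pap2}. This method starts from an endomorphism or an algebraic cycle, and extracts relations among periods from its various realizations. As it stands, it does not apply to invariants that are only known to exist in \'etale cohomology, such as torsion classes or the Tate classes on a hypothetical counterexample to the Mumford--Tate conjecture. Nor does it apply to the Shimura varieties of exceptional type, which are not known to carry a family of motives.

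The purpose of this paper is to prove height bounds of the second kind from hypotheses of the first kind. Our argument uses no periods and no $p$-adic Hodge theory. It takes place on the finite level covers of the curve, and its main input is the arithmetic Hodge index theorem.

\subsection{Degenerating families}
\label{ss:families}

Let $U$ be a smooth geometrically connected curve over a number field $k\subset\C$, and let $C$ be its smooth compactification. Fix a Weil height $h\ge 1$ on $C$ attached to a divisor of positive degree.

An \emph{arithmetic local system} on $U$ consists of a local system $L$ of free $\Z$-modules of finite rank $r$ on $U(\C)$, a smooth model $\mathcal U$ of $U$ over some $\co_k[1/N]$, and, for every prime $\ell\nmid N$, a lisse $\Z_\ell$-sheaf $L_\ell$ on $\mathcal U[1/\ell]$ whose restriction to $U(\C)$ is identified with $L\otimes\Z_\ell$. No further compatibility between different $\ell$ is required. The cohomology modulo torsion of any smooth projective family over $U$ is an example.

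Let $\Gamma\subset\GL_r(\Z)$ be the monodromy group of $L$, and let $G\subset\GL_{r,\Q}$ be its Zariski closure.

\begin{hypothesis}\label{hyp}
We assume the following.
\begin{enumerate}
\item The group $G$ is connected and semisimple, with $\Q$-simple adjoint group. The group $\Gamma$ lies in the image of $G^{sc}(\Q)$, where $G^{sc}$ is the simply connected cover.
\item There is a point $P\in C(k)\smallsetminus U(k)$ whose local monodromy $\gamma\in\Gamma$ is unipotent and nontrivial.
\end{enumerate}
\end{hypothesis}

\begin{remark}\label{rem:cover}
Suppose only that the identity component of $G$ is semisimple with $\Q$-simple adjoint group, and that some local monodromy has infinite order. Then Hypothesis \ref{hyp} holds after enlarging $k$ and passing to a finite \'etale cover of $U$. Indeed, local monodromy is quasi-unipotent, $\Gamma$ is finitely generated, and for connected $G$ the cokernel of $G^{sc}(\Q)\to G(\Q)$ is abelian of finite exponent.
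\end{remark}

Let $F/k$ be a finite extension, and let $s\in U(F)$. The group $\pi_1(U_F,\bar s)$ acts on the fiber $L_{\ell,\bar s}$, with image $\Pi_\ell$, and the point $s$ maps $\Gal(\bar F/F)$ into $\Pi_\ell$. Denote by $G_\ell(s)$ the Zariski closure of this Galois image, and set
\[
H_\ell(s)=\mathrm{Image}\big(\Pi_\ell\cap G_\ell(s)\to \GL(L_{\ell,\bar s}/\ell L_{\ell,\bar s})\big).
\]
This finite group contains the mod $\ell$ Galois image, and fixes the reduction of every Galois-invariant integral tensor.

Let $\Omega_\ell$ be the set of $\Gamma$-conjugates of the cyclic group generated by $\gamma$ mod $\ell$. Equivalently, it is the set of inertia subgroups above $P$ in the mod $\ell$ monodromy group. As $P$ is rational, $\Pi_\ell$ acts on $\Omega_\ell$ by conjugation.

Finally, let $w(s)$ be the number of finite places of $F$ at which $s$ and $P$ have the same reduction on a fixed projective model of $C$. Our main result, proved in \S\ref{ss:main proof}, is the following.

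\begin{bigtheorem}\label{big:main}
There are constants $c,\delta>0$ with the following property. For every finite extension $F/k$, of degree $d$ over $\Q$, and every $s\in U(F)$,
\begin{enumerate}
\item there are at most $cd$ primes $\ell\le h(s)^\delta$ for which $H_\ell(s)$ acts intransitively on $\Omega_\ell$;
\item there are at most $c(d+w(s))$ primes $\ell\le h(s)^\delta$ for which $\Gal(\bar F/F)$ acts intransitively on $\Omega_\ell$.
\end{enumerate}
\end{bigtheorem}

In particular, if the $H_\ell(s)$ are intransitive for all $\ell$ beyond a fixed bound, then $h(s)$ is bounded by a power of $d$. The bound does not involve the size of the invariants responsible for the intransitivity.

\subsection{Open image theorems}

Transitive subgroups of finite groups of Lie type are rare, and so Theorem \ref{big:main} usually forces the Galois image at a point of large height to be as large as possible. Let $W\subset \Q^r$ be the step of index $-1$ in the monodromy filtration of $\log\gamma$, centered at $0$.

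\begin{bigtheorem}\label{big:open}
Assume Hypothesis \ref{hyp} and one of the following.
\begin{enumerate}
\item $G$ has type $G_2$, $F_4$, $E_6$, $E_7$, or $E_8$, and every $\Pi_\ell$ lies in $G\cdot\mathbb G_m$.
\item $G$ is the symplectic group of an alternating form on $\Q^r$, every $\Pi_\ell$ consists of similitudes, and $\gamma$ is not a transvection.
\item $G$ is the special orthogonal group of a quadratic form on $\Q^r$ with $r\ge 9$, every $\Pi_\ell$ consists of similitudes, and $2\le\dim W\le \frac r2-2$.
\end{enumerate}
Then there are $c,\kappa>0$ such that every $s\in U(\bar k)$ with
\[
h(s)\ge c\cdot[k(s):\Q]^\kappa
\]
satisfies $G_{\Q_\ell}\subset G_\ell(s)$ for some prime $\ell$.
\end{bigtheorem}

This is a polynomial form of the theorem of Cadoret--Tamagawa, for the points that are exceptional at every $\ell$. Two consequences are proved in \S\ref{ss:consequences}.

\begin{bigtheorem}\label{big:shimura}
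In each of the following cases there are $c,\kappa>0$ such that the stated conclusion holds for every $s\in U(\bar k)$ with $h(s)\ge c\cdot[k(s):\Q]^\kappa$.
\begin{enumerate}
\item Let $S$ be a Shimura variety of neat level, attached to a $\Q$-simple adjoint group of type $E_6$ or $E_7$. Let $U\to S$ have Hodge generic image, and assume that some point of $C$ maps to the Baily--Borel boundary. Then the image of $s$ is Hodge generic.
\item Let $A\to U$ be a polarized abelian scheme with monodromy Zariski dense in $\Sp_{2g}$, and with potential toric rank at least $2$ at some point of $C$. Then the Mumford--Tate group and all $\ell$-adic monodromy groups of $A_s$ are $\GSp_{2g}$.
\end{enumerate}
\end{bigtheorem}

In case (1), this says that the intersections of the curve with special subvarieties of positive codimension have height polynomial in their degree, uniformly in the special subvariety.

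\subsection{Brauer groups}

Part (2) of Theorem \ref{big:main} applies to classes that exist only modulo $\ell$. In \S\ref{s:orthogonal} we use it on the orthogonal Shimura varieties of \cite{HMP}, to count the primes $\ell$ at which a point carries a Galois-invariant vector mod $\ell$ without lying on a special divisor. For K3 surfaces such vectors are transcendental Brauer classes.

\begin{bigtheorem}\label{big:brauer}
Let $X\to U\subset\A^1_\Q$ be a family of polarized K3 surfaces, with generic transcendental lattice $T$ of rank at least $6$. Assume that the Zariski closure of the monodromy on $T$ contains $\SO(T)$, and that the local monodromy at $\infty$ has infinite order. Then the number of primes dividing the order of
\[
\Br(X_{a,\bar\Q})^{\Gal(\bar\Q/\Q)}
\]
is bounded as $a$ runs over the integers in $U(\Q)$.
\end{bigtheorem}

V\'arilly-Alvarado \cite{VA} has conjectured a uniform bound for such Brauer groups, and Cadoret--Charles \cite{CC} proved one for the $\ell$-primary part, with $\ell$ fixed, in one-parameter families. Theorem \ref{big:brauer} concerns all $\ell$ at once.

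\begin{remark}
These results fall short of the conjectures that motivate them. Theorem \ref{big:brauer} bounds the number of primes, not their size. Theorem \ref{big:shimura} does not prove the Zilber--Pink conjecture for curves in the exceptional Shimura varieties, for which one would also need an analogue of the Masser--W\"ustholz estimates. Finally, the method needs a degeneration, and gives no bound in terms of the degree alone on a complete curve.
\end{remark}

\subsection{Idea of the proof}

The subgroup $H_\ell(s)$ defines a finite \'etale cover $X_\ell\to U_F$, to which $s$ lifts as an $F$-rational point $x_\ell$. At each place where $s$ is close to $P$, the lift $x_\ell$ is close to one of the points of the compactified cover above $P$.

The decomposition theorem of Weil, Sprind\v zuk, and Bombieri \cite{Bom} says that, when places are weighted by their contribution to $h(s)$, the points above $P$ occur in proportion to their multiplicities. We need this with an error term polynomial in the degree of the cover. To obtain it we give each point of the cover the Green function of a small disc, as in the work of Bost \cite{Bost}. All the relevant intersection numbers can then be computed on the projective line, and the Hodge index theorem gives the estimate. No equation for the cover is needed, and neither are bounds for its Arakelov invariants such as those of \cite{Jav}.

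At a finite place of good reduction, the action of inertia shows that $x_\ell$ can only approach an unramified point. Thus $x_\ell$ is integral with respect to the ramified points, away from $O(d)$ places and the places above $\ell$. This is the setting of Runge's method, which Bilu and Parent \cite{BP} applied to modular curves of varying level. Runge's method requires more Galois orbits of points at infinity than places, whereas intransitivity only provides two orbits on each $X_\ell$. The fiber product of many of the $X_\ell$ has enough orbits, but its degree is too large to give a polynomial bound.

We therefore use the covers only two at a time. The events ``$x_\ell$ is close to a chosen set of ramified points'' turn out to be nearly pairwise independent as $\ell$ varies. As in Fisher's inequality, a finite probability space cannot carry more nontrivial pairwise independent events than it has points. This bounds the number of primes $\ell$ by the number of places.

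\subsection{Organization of the paper}

In \S\ref{s:equi} we prove the uniform decomposition theorem for covers of the projective line, and in \S\ref{s:pairs} we restate it as a pairwise independence property for covers of $U$. Theorem \ref{big:main} is proved in \S\ref{s:galois}, and Theorems \ref{big:open} and \ref{big:shimura} in \S\ref{s:open}. Orthogonal Shimura varieties and Theorem \ref{big:brauer} are treated in \S\ref{s:orthogonal}.

\subsection{Notation and conventions}

For a place $v$ of a number field $F$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$, and
\[
\omega_v=[F_v:\Q_v]/[F:\Q].
\]
The Weil height of $a\in F$ is $\mathrm{ht}(a)=\sum_v\omega_v\log^+|a|_v$. Arithmetic intersection numbers are normalized by the same weights. We write $\C_v$ for the completed algebraic closure of $F_v$. At finite places, analytic spaces are understood in the sense of Berkovich. The smooth compactification of a curve $X$ is $\bar X$. A set of geometric points of an $F$-scheme is \emph{$F$-rational} if it is stable under $\Gal(\bar F/F)$.

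\section{Equidistribution in \'etale covers}
\label{s:equi}

Throughout \S\ref{s:equi} we fix a finite set $\Sigma\subset\bar\Q$ containing $0$, and implied constants depend only on $\Sigma$. Let $F$ be a number field containing $\Sigma$, and let $n\ge2$. Let $X$ be a smooth, projective, geometrically connected curve over $F$, and let
\[
f:X\to\PP^1
\]
be a finite morphism of degree $m$, unramified outside $\Sigma\cup\{\infty\}$. We assume that the Galois closure of $f$ over $\bar F$ has degree at most $n$. The coordinate on $\PP^1$ is denoted $t$.

\subsection{Small discs}

Set $\epsilon_v=1/2$ if $v$ is archimedean, and $\epsilon_v=1$ if $v$ lies above a prime $p>n$. If $v$ lies above $p\le n$, let $\epsilon_v$ be the largest integral power of $p$ not exceeding $(2n)^{-n}$. For $a\in F$ define
\[
r_v(a)=\epsilon_v\cdot\min\big(\{1\}\cup\{|a-\sigma|_v:\sigma\in\Sigma,\ \sigma\ne a\}\big),
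\]
and let $\Delta_v(a)$ be the open disc $|t-a|_v<r_v(a)$ over $\C_v$. We have $r_v(a)=1$ for almost all $v$. Chebyshev's bound for the number of primes $p\le n$ gives
\begin{equation}\label{radius}
0\le R(a):=-\sum_v\omega_v\log r_v(a)\ll n^2+\mathrm{ht}(a).
\end{equation}

We use the following theorem of Dwork and Robba \cite{DR}; see also \cite{BB}. Let $Z\to\A^1$ be a finite morphism of degree at most $n$ from a smooth curve over $\C_p$, \'etale over the open disc of radius $\rho$ about $0$. If $p>n$, it splits completely over that disc. If $p\le n$, it splits completely over the open disc of radius $\rho/(np^{1/(p-1)})$. Note that $p^{1/(p-1)}\le 2$.

\begin{lemma}\label{lem:separate}
For every $a\in F$ and every $v$, each connected component of $f^{-1}(\Delta_v(a))$ contains exactly one point of $f^{-1}(a)$.
\end{lemma}

\begin{proof}
Set $\rho=r_v(a)/\epsilon_v$, so that $f$ is \'etale over $0<|t-a|_v<\rho$. Let $e\le n$ be the ramification index above $a$ in the Galois closure of $f$, and let $Z$ be the normalization of the pullback of $X$ along $t=a+z^e$. By Abhyankar's lemma, $Z$ is \'etale over $|z|_v<\rho^{1/e}$. It splits completely over the preimage $\Delta'$ of $\Delta_v(a)$. For archimedean $v$ this holds because a disc is simply connected, and for finite $v$ it follows from the theorem just quoted.

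The sections give finite maps $\sigma_i:\Delta'\to f^{-1}(\Delta_v(a))$. Their images are closed and connected, and cover the target. The only point above $a$ in the image of $\sigma_i$ is $\sigma_i(0)$.

Suppose the images of $\sigma_i$ and $\sigma_j$ meet at a point not above $a$. Then for some $e$-th root of unity $\zeta$, the maps $\sigma_i(z)$ and $\sigma_j(\zeta z)$ define two sections of an \'etale cover of the punctured disc that meet. They are therefore equal, and $\sigma_i(0)=\sigma_j(0)$. Thus images belonging to different points of $f^{-1}(a)$ are disjoint.
\end{proof}

\subsection{Adelic divisors}

We use the intersection theory of adelic divisors of \cite{Zhang}. A semipositive adelic divisor $\widehat E=(E,g_{E,v})$ on a curve has a height function $h_{\widehat E}$ and positive curvature measures $\mu_{\widehat E,v}$. For two such divisors we have, by \cite{CLT},
\begin{equation}\label{induction}
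\widehat D\cdot\widehat E=h_{\widehat E}(D)+\sum_v\omega_v\int g_{D,v}\,d\mu_{\widehat E,v}.
\end{equation}

For $a\in F$, let $\widehat a$ be the divisor $[a]$ on $\PP^1$ with the Green functions
\[
g_{a,v}=\log^+\big(r_v(a)/|t-a|_v\big).
\]
It is semipositive. Its curvature is the uniform probability measure on the boundary of $\Delta_v(a)$, which is a circle or a single point, and $g_{a,v}$ vanishes there. As $\widehat a$ is linearly equivalent to $[\infty]$ with the Green functions $\log\max(r_v(a),|t-a|_v)$, we have
\begin{equation}\label{self height}
h_{\widehat a}(a)=-R(a).
\end{equation}

Now let $B\subset f^{-1}(a)$ be a nonempty $F$-rational set of geometric points. Write $e_Q$ for the ramification index of $f$ at $Q$, and put $e(B)=\sum_{Q\in B}e_Q$. Define $g_{B,v}$ to equal $g_{a,v}\circ f$ on those components of $f^{-1}(\Delta_v(a))$ that meet $B$, and to vanish elsewhere. By Lemma \ref{lem:separate} this is a continuous Green function for $\sum_{Q\in B}e_Q[Q]$. Denote the resulting pair by $\widehat B$, and set $\widehat\emptyset=0$. If $B^c$ is the complement of $B$ in $f^{-1}(a)$, then
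\[
\widehat B+\widehat{B^c}=f^*\widehat a.
\]

\begin{lemma}
The pair $\widehat B$ is a semipositive adelic divisor.
\end{lemma}

\begin{proof}
At an archimedean place $g_{B,v}$ is nonnegative, and is harmonic away from $B$ wherever it is positive. It is therefore subharmonic away from $B$.

At a finite place we have $r_v(a)=|\pi_v|_v$ for some $\pi_v\in F_v^\times$. The coordinates $(t-a)/\pi_v$ define a smooth model of $\PP^1$ over $\co_F$, on which the closure of $a$ induces the Green functions $g_{a,v}$. Let $\mathcal X$ be the normalization of this model in $X$. The pullback to $\mathcal X$ of the closure of $a$ is an effective horizontal Cartier divisor.

The formal fibers of $\mathcal X$ are connected, because $\mathcal X$ is normal \cite[Lemma 7.3.5]{dJ}. The decomposition of $f^{-1}(\Delta_v(a))$ into the parts belonging to $B$ and $B^c$ descends to $F_v$, and so the closures of $B$ and $B^c$ in $\mathcal X$ are disjoint. The part of our divisor supported on the closure of $B$ is therefore Cartier. It induces the functions $g_{B,v}$, and is relatively nef because it is effective and horizontal.
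\end{proof}

\begin{lemma}\label{lem:self}
We have $\widehat B\cdot\widehat B=\widehat B\cdot f^*\widehat a=-e(B)R(a)$.
\end{lemma}

\begin{proof}
We have $0\le g_{B,v}\le g_{a,v}\circ f$ and $0\le\mu_{\widehat{B^c},v}\le\mu_{f^*\widehat a,v}$, while
\[
\int (g_{a,v}\circ f)\,d\mu_{f^*\widehat a,v}=m\int g_{a,v}\,d\mu_{\widehat a,v}=0.
\]
Hence the integrals in (\ref{induction}) vanish for both $\widehat B\cdot\widehat{B^c}$ and $\widehat B\cdot f^*\widehat a$. The first number is zero, since $g_{B^c,v}$ vanishes on $B$. The second is $e(B)h_{\widehat a}(a)$, and we conclude by (\ref{self height}).
\end{proof}

For $B\subset f^{-1}(0)$ and $x\in X(F)$ with $f(x)\ne0$, define the \emph{proximity} of $x$ to $B$ by
\[
\lambda_B(x)=\sum_v\omega_v\,g_{B,v}(x).
\]

\begin{lemma}\label{lem:mixed}
Let $x\in X(F)$ have image $a=f(x)\notin\Sigma\cup\{\infty\}$, and let $\widehat x$ be the adelic divisor attached to $\{x\}\subset f^{-1}(a)$. For every $F$-rational $B\subset f^{-1}(0)$ we have
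\[
0\le\widehat x\cdot\widehat B-\lambda_B(x)\le m\log3.
\]
\end{lemma}

\begin{proof}
By (\ref{induction}) the difference is $\sum_v\omega_v\int g_{x,v}\,d\mu_{\widehat B,v}$. Each integral lies between $0$ and $m\int g_{a,v}\,d\mu_{\widehat 0,v}$.

If $v$ is finite, then at the boundary point of $\Delta_v(0)$ we have $|t-a|_v\ge|a|_v\ge r_v(a)$, and the last integral vanishes.

If $v$ is archimedean, put $\rho=r_v(0)$. The integral vanishes unless $\Delta_v(a)$ meets the circle $|t|=\rho$. In that case $r_v(a)\le|a|/2$ forces $|a|\le2\rho$ and $r_v(a)\le\rho$. On the circle we then have $g_{a,v}\le\log(3\rho/|t-a|)$, and the mean of this function is at most $\log 3$ by Jensen's formula.
\end{proof}

\subsection{The decomposition theorem}

For a fixed cover, the following is due to Bombieri \cite{Bom}. What we need is the dependence on $n$.

\begin{theorem}\label{thm:decomposition}
If $x\in X(F)$ has image $a\notin\Sigma\cup\{\infty\}$, and $B\subset f^{-1}(0)$ is $F$-rational, then
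\[
\Big|\lambda_B(x)-\frac{e(B)}m\,\mathrm{ht}(a)\Big|\ll n^3\sqrt{1+\mathrm{ht}(a)}.
\]
\end{theorem}

\begin{proof}
Set $Z=f^{-1}(0)$ and $p=e(B)/m$. The definition of $\lambda_Z$ gives
\begin{equation}\label{total}
\mathrm{ht}(a)-R(0)\le\lambda_Z(x)\le\mathrm{ht}(a).
\end{equation}
The adelic $\Q$-divisors
\[
D_1=\widehat B-p\widehat Z,\qquad D_2=\widehat x-\tfrac1m\widehat Z
\]
have degree zero. By Lemma \ref{lem:self} we have $D_1\cdot\widehat Z=0$. Lemmas \ref{lem:self} and \ref{lem:mixed}, together with (\ref{radius}) and (\ref{total}), give
\begin{align*}
-D_1^2&=e(B)(1-p)R(0)\ll n^3,\\
-D_2^2&=R(a)+\tfrac2m\,\widehat x\cdot\widehat Z+\tfrac1mR(0)\ll n^2+\mathrm{ht}(a),\\
D_1\cdot D_2&=\lambda_B(x)-p\,\mathrm{ht}(a)+O(n^2).
\end{align*}
By the arithmetic Hodge index theorem of Faltings and Hriljac, in the adelic form of \cite{YZ}, the intersection pairing is negative semidefinite on differences of semipositive adelic divisors of degree zero. The claim now follows from the Cauchy--Schwarz inequality.
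\end{proof}

\section{Pairwise independence}
\label{s:pairs}

We return to the curve $U\subset C$ and the point $P$ of \S\ref{ss:families}. From now on, constants depend only on these and on the arithmetic local system.

\subsection{Normalizations}
\label{ss:normalize}

Choose $t\in k(C)$ with a simple zero at $P$. Choose a finite set $\Sigma\subset\bar k$ containing $0$ such that $\Sigma\cup\{\infty\}$ contains the branch values of $t$ and the image of $C\smallsetminus U$. In proving Theorem \ref{big:main} we may make the following changes, at the cost of adjusting $c$ and $\delta$.

First, we enlarge $k$ so that it contains $\Sigma$. This multiplies $d$ and $w(s)$ by bounded factors, and can only shrink the groups whose intransitivity is in question. Second, we replace $U$ by $t^{-1}(\A^1\smallsetminus\Sigma)$, which discards finitely many points. Third, as any two of our heights are within bounded multiples of one another, we take
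\[
h(s)=1+\mathrm{ht}(t(s))/\deg(t).
\]
Finally, we enlarge $N$ so that $\mathcal U$ is the complement of a finite \'etale divisor in a smooth projective model of $C$, and so that $t$ is a local equation for the section $P$.

\subsection{Weights on places}
\label{ss:weights}

Fix $s\in U(F)$. Suppose we are given geometrically connected finite \'etale covers $X_i\to U_F$, indexed by a finite nonempty set, and points $x_i\in X_i(F)$ above $s$. Assume that $X_i\times_UX_j$ is geometrically connected whenever $i\ne j$.

Composing with $t$, we view $C$, the $\bar X_i$, and the compactified fiber products as covers of $\PP^1$. Let $n\ge2$ bound the degrees of all their geometric Galois closures, and form the discs $\Delta_v(0)$ of \S\ref{s:equi} using this $n$.

We say that $s$ is \emph{close to $P$} at $v$ if it lies in the component of $t^{-1}(\Delta_v(0))$ containing $P$. In this case set
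\[
\nu_v=\frac{\omega_v}{h(s)}\log\frac{r_v(0)}{|t(s)|_v}>0,
\]
and otherwise set $\nu_v=0$. If $s$ is close to $P$ at $v$, then by Lemma \ref{lem:separate} the component of the preimage of $\Delta_v(0)$ in $\bar X_i$ that contains $x_i$ has a unique point above $t=0$, and that point lies above $P$. We say that $x_i$ is \emph{close} to it.

For each $i$ let $B_i$ be an $F$-rational set of geometric points of $\bar X_i$ above $P$. Put
\[
p_i=e(B_i)/\deg(X_i/U).
\]
Let $\phi_i(v)=1$ if $s$ is close to $P$ and $x_i$ is close to a point of $B_i$ at $v$, and let $\phi_i(v)=0$ otherwise. Because $x_i$ and $B_i$ are $F$-rational, this depends only on the place $v$ of $F$.

\begin{proposition}\label{prop:pairwise}
There is a constant $c_0$ such that, with $\eta=c_0n^3h(s)^{-1/2}$, the numbers
\[
\sum_v\nu_v-1,\qquad\sum_v\nu_v\phi_i(v)-p_i,\qquad\sum_v\nu_v\phi_i(v)\phi_j(v)-p_ip_j\quad(i\ne j)
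\]
all have absolute value at most $\eta$.
\end{proposition}

\begin{proof}
The map $t$ is unramified at $P$, so ramification indices above $P$ are the same over $C$ as over $\PP^1$. The first two estimates follow from Theorem \ref{thm:decomposition} applied to $(C,s,\{P\})$ and to $(\bar X_i,x_i,B_i)$, after dividing by $h(s)$.

For the third, apply the theorem to the compactification of $X_i\times_UX_j$, the point $(x_i,x_j)$, and the set $B_{ij}$ of points mapping to both $B_i$ and $B_j$. The point $(x_i,x_j)$ is close to $B_{ij}$ at $v$ exactly when $\phi_i(v)\phi_j(v)=1$. Counting points in the fiber over a complex point near $P$ gives $e(B_{ij})=e(B_i)e(B_j)$.
\end{proof}

\section{Galois images at points of large height}
\label{s:galois}

We keep Hypothesis \ref{hyp} and the normalizations of \S\ref{ss:normalize}. Write $\bar\Gamma_\ell\subset\bar\Pi_\ell$ for the reductions of $\Gamma$ and $\Pi_\ell$ modulo $\ell$.

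\subsection{The level covers}
\label{ss:level}

The $\Gamma$-conjugates of $\log\gamma$ span a nonzero ideal of $\Lie(G)$ defined over $\Q$, and hence span $\Lie(G)$. Fix conjugates
\[
\gamma_1,\ldots,\gamma_b\in\Gamma,\qquad b\ge2,
\]
of $\gamma$ whose logarithms span $\Lie(G)$. They generate a Zariski dense subgroup of $G$.

The strong approximation theorem \cite[Theorem 5.4]{Nori} asserts that a finitely generated Zariski dense subgroup of $G^{sc}(\Q)$ is dense in $\prod_{\ell\ge\ell_0}G^{sc}(\Z_\ell)$ for $\ell_0$ large. Apply it to the preimages of $\Gamma$ and of $\langle\gamma_1,\ldots,\gamma_b\rangle$. We obtain an $\ell_0>N$ such that, for all distinct primes $\ell,\ell'\ge\ell_0$,
\begin{itemize}
\item $\bar\Gamma_\ell$ is the image of $G^{sc}(\F_\ell)$, and is generated by $\gamma_1,\ldots,\gamma_b$;
\item the map $\Gamma\to\bar\Gamma_\ell\times\bar\Gamma_{\ell'}$ is surjective.
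\end{itemize}

Fix $s\in U(F)$ and $\ell\ge\ell_0$. Let $H\subset\bar\Pi_\ell$ be any subgroup containing the image of $\Gal(\bar F/F)$, so that
\begin{equation}\label{supplement}
\bar\Pi_\ell=\bar\Gamma_\ell\cdot H.
\end{equation}
The set $\bar\Pi_\ell/H$ defines a finite \'etale cover $X_H\to U_F$, which is geometrically connected by (\ref{supplement}). The identity coset defines a point $x_H\in X_H(F)$ above $s$. Two such covers attached to distinct primes have geometrically connected fiber product.

\begin{lemma}\label{lem:choose B}
If $H$ acts intransitively on $\Omega_\ell$, there is an $F$-rational set $B$ of points of $\bar X_H$ above $P$, all of them ramified over $C$, such that
\[
\frac1b\le\frac{e(B)}{\deg(X_H/U)}<1.
\]
\end{lemma}

\begin{proof}
Let $D\subset\bar\Pi_\ell$ be a decomposition group at $P$. The closed points of $\bar X_H$ above $P$ correspond to the double cosets $D\backslash\bar\Pi_\ell/H$. As $D$ normalizes its inertia subgroup, the transitive $\bar\Pi_\ell$-set $\Omega_\ell$ is a quotient of $\bar\Pi_\ell/D$. Hence there are at least two closed points above $P$.

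If all of them are ramified, let $B$ be the complement of one whose contribution to the degree is smallest. Then $e(B)$ is at least half the degree.

Otherwise let $B$ be the set of all ramified points above $P$. Then $e(B)$ is less than the degree, and equals the number of elements of $\bar\Pi_\ell/H$ moved by $\gamma$. The conjugates $\gamma_1,\ldots,\gamma_b$ generate a transitive group on this set, which has at least two elements. Every element is thus moved by some $\gamma_i$, and so $b\cdot e(B)\ge\deg(X_H/U)$.
\end{proof}

\subsection{The finite places}

The next lemma is the reason for defining $H_\ell(s)$ by means of a Zariski closure.

\begin{lemma}\label{lem:inertia}
Let $H=H_\ell(s)$. If $s$ is close to $P$ at a finite place $v\nmid N\ell$, then the point of $\bar X_H$ to which $x_H$ is close at $v$ is unramified over $C$.
\end{lemma}

\begin{proof}
The function $t$ identifies the residue disc of $P$ at $v$ with the open unit disc. The component of $t^{-1}(\Delta_v(0))$ through $P$ is the subdisc $|t|_v<r_v(0)$, and so $s$ and $P$ have the same reduction.

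Let $\co$ be the ring of integers in the completed maximal unramified extension of $F_v$, and let $p$ be its residue characteristic. Completing along the section $P$ gives a morphism
\[
Y=\Spec\big(\co[[t]][1/t]\big)\to\mathcal U[1/\ell],
\]
through which the point $s$ factors over $\co[1/p]$. By Abhyankar's lemma \cite[XIII, 5.3]{SGA1}, the connected finite \'etale covers of $Y$ are obtained by extracting roots of $t$ of order prime to $p$.

It follows that the image $I\subset\Pi_\ell$ of $\pi_1(Y,\bar s)$ is topologically generated by a conjugate of the unipotent element $\gamma$. It also follows that the inertia group of $F_v$ maps onto a subgroup of finite index in $I$, because $t(s)$ has nonzero valuation. This subgroup has the same Zariski closure as $I$. Hence $I\subset\Pi_\ell\cap G_\ell(s)$, and $I$ fixes the identity coset in $\bar\Pi_\ell/H$.

The pullback of $X_H$ to $Y[1/p]$ therefore has a section through $x_H$. As $\bar X_H\to C$ is finite and $\co[[t]][1/p]$ is normal, this section extends across $t=0$, and defines an analytic section of $\bar X_H\to C$ over the residue disc of $P$. Its value at $P$ is unramified, and is the point to which $x_H$ is close.
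\end{proof}

\subsection{Proof of Theorem \ref{big:main}}
\label{ss:main proof}

Let $\mathcal L$ be the set of primes $\ell_0\le\ell\le h(s)^\delta$ at which the group in question is intransitive. We may assume that $\mathcal L$ is nonempty. For $\ell\in\mathcal L$, take $H=H_\ell(s)$ in part (1), and take $H$ to be the mod $\ell$ Galois image in part (2). Let $X_\ell$, $x_\ell$, and $B_\ell$ be the cover, point, and set supplied by \S\ref{ss:level}. We use the notation of \S\ref{ss:weights}.

Each $X_\ell\times_UX_{\ell'}$ is geometrically dominated by a Galois cover of $U$ of degree at most $(\ell\ell')^{r^2}$. Writing $u=\deg(t)$, we may therefore take
\[
n\le u!\cdot h(s)^{2r^2u\delta}.
\]
Fix $\delta>0$ so small that $\delta(1+8r^2u)<1/2$. Points of bounded height are accounted for by enlarging $c$, so we may assume that $h(s)$ is large enough that
\begin{equation}\label{small error}
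\#\mathcal L\cdot\eta<\frac1{2bn}.
\end{equation}
Set $q=\min_\ell(1-p_\ell)$. By Lemma \ref{lem:choose B},
\begin{equation}\label{variance}
q\ge\frac1n,\qquad p_\ell(1-p_\ell)\ge\frac qb\quad\text{for all }\ell\in\mathcal L.
\end{equation}
Let $T$ be the set of places of $F$ dividing $N\infty$, so that $\#T\ll d$. Let $\bm p$ be the column vector with entries $p_\ell$.

\smallskip
We begin with part (2). Consider the symmetric matrix
\[
M_{\ell\ell'}=\sum_v\nu_v\,\phi_\ell(v)\phi_{\ell'}(v),\qquad\ell,\ell'\in\mathcal L.
\]
Its rank is at most the number of places with $\nu_v>0$, which is $O(d+w(s))$. On the other hand, Proposition \ref{prop:pairwise} shows that
\[
M=\bm p\,\bm p^{\,\mathrm t}+\mathrm{diag}\big(p_\ell(1-p_\ell)\big)+E,
\]
where the entries of $E$ have absolute value at most $\eta$. By (\ref{small error}) and (\ref{variance}), the operator norm of $E$ is smaller than every entry of the diagonal matrix. Thus $M$ is positive definite, and its rank is $\#\mathcal L$. This proves (2).

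\smallskip
In part (1), Lemma \ref{lem:inertia} shows that $\phi_\ell$ is supported on $T$ and the places above $\ell$. We first show that the latter are negligible for most $\ell$. Set
\[
\beta_\ell=\sum_{v\mid\ell}\nu_v\phi_\ell(v),
\]
and choose $\ell_1\in\mathcal L$ with $1-p_{\ell_1}=q$. The function $\phi_{\ell_1}$ vanishes at the places above every other $\ell\in\mathcal L$, and so
\[
\sum_{\ell\ne\ell_1}\beta_\ell\le\sum_v\nu_v\big(1-\phi_{\ell_1}(v)\big)\le q+2\eta\le2q.
\]
Hence the set $\mathcal L'=\{\ell\in\mathcal L:\beta_\ell\le q/(2b)\}$ omits at most $4b+1$ elements of $\mathcal L$.

Now consider
\[
M'_{\ell\ell'}=\sum_{v\in T}\nu_v\,\phi_\ell(v)\phi_{\ell'}(v),\qquad\ell,\ell'\in\mathcal L',
\]
which has rank at most $\#T$. For $\ell\ne\ell'$ the product $\phi_\ell\phi_{\ell'}$ is supported on $T$. Proposition \ref{prop:pairwise} therefore gives
\[
M'=\bm p\,\bm p^{\,\mathrm t}+\mathrm{diag}\big(p_\ell(1-p_\ell)-\beta_\ell\big)+E,
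\]
with $\bm p$ and $E$ restricted to $\mathcal L'$. Every entry of the diagonal matrix is at least $q/(2b)\ge1/(2bn)$, so $M'$ is positive definite by (\ref{small error}). We conclude that
\[
\#\mathcal L\le\#T+4b+1\ll d.
\]
The primes below $\ell_0$ are absorbed into $c$, and Theorem \ref{big:main} is proved. \qed

\section{Open image theorems}
\label{s:open}

In this section we deduce Theorems \ref{big:open} and \ref{big:shimura}. The phrase ``$\ell$ is large'' means that $\ell$ exceeds a bound independent of $s$ and $F$.

\subsection{Transitive subgroups}

We use two consequences of the classification of factorizations of almost simple groups. Let $A$ be a finite almost simple group with socle $S$, of Lie type in characteristic $\ell\ge5$.

\begin{enumerate}
\item[(F1)] If $S$ is of exceptional type, then $A$ is not a product $A_1A_2$ of two subgroups neither of which contains $S$. This is proved in \cite{HLS}.
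\item[(F2)] Suppose $S$ is the simple symplectic or orthogonal group of an $r$-dimensional space over $\F_\ell$, and $A$ consists of projective similitudes. Let $j\ge2$ be the dimension of a totally isotropic subspace. In the orthogonal case assume that $r\ge9$ and $j\le\frac r2-2$. If $A_1\subset A$ satisfies $A_1S=A$ and is transitive on the totally isotropic $j$-spaces, then $A_1=A$. Indeed, otherwise a maximal subgroup containing $A_1$ would not contain $S$, and would give a maximal factorization with the parabolic subgroup $P_j$ as its other factor. No such factorization occurs in the tables of \cite[Theorem A]{LPS}.
\end{enumerate}

\begin{lemma}\label{lem:transitive}
Under the hypotheses of Theorem \ref{big:open}, if $\ell$ is large and $H_\ell(s)$ is transitive on $\Omega_\ell$, then $H_\ell(s)\supset\bar\Gamma_\ell$.
\end{lemma}

\begin{proof}
The group $\bar\Gamma_\ell$ is perfect, so it suffices to prove the inclusion modulo a central subgroup and then take commutators.

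In cases (2) and (3) the subspace $W$ is totally isotropic. Its dimension is $\sum_i\lfloor m_i/2\rfloor$, where the $m_i$ are the sizes of the Jordan blocks of $\gamma$. In the symplectic case blocks of odd size occur in pairs, so $\dim W\ge2$ unless $\gamma$ is a transvection. For large $\ell$, the reduction of $W$ is the corresponding step in the monodromy filtration of $\log\gamma$ mod $\ell$, and depends only on the group generated by $\gamma$ mod $\ell$. Thus $\Omega_\ell$ maps equivariantly onto the set of totally isotropic subspaces of dimension $\dim W$, and we conclude by (\ref{supplement}) and (F2).

In case (1), write $G^{ad}(\F_\ell)=\prod_\lambda A_\lambda$. Each $A_\lambda$ is almost simple, with socle $S_\lambda$ of exceptional type and $A_\lambda/S_\lambda$ abelian. The image of $\bar\Gamma_\ell$ is $\prod S_\lambda$. As $G^{ad}$ is $\Q$-simple and $\ell$ is large, every component $\gamma_\lambda$ of $\gamma$ is nontrivial. Let $\Omega_\lambda$ be the set of $S_\lambda$-conjugates of $\langle\gamma_\lambda\rangle$. The image $J$ of $H_\ell(s)$ in $\prod A_\lambda$ is transitive on $\prod\Omega_\lambda$.

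Let $J_\lambda$ be the projection of $J$ to $A_\lambda$. Then $J_\lambda S_\lambda$ is the product of $J_\lambda$ and the stabilizer of a point of $\Omega_\lambda$, and so $J_\lambda\supset S_\lambda$ by (F1).

Next let $J_{\lambda\mu}$ be the projection to two distinct factors. If $J_{\lambda\mu}\to J_\lambda$ were injective, then $J_{\lambda\mu}$ would be almost simple, with its socle acting transitively on each of $\Omega_\lambda$ and $\Omega_\mu$. Being transitive on $\Omega_\lambda\times\Omega_\mu$, it would be the product of two point stabilizers, contradicting (F1). So the kernel is a nontrivial normal subgroup of $J_\mu$, and contains $S_\mu$.

It follows that $[J,J]\subset\prod S_\lambda$ surjects onto every factor and every pair of factors. By Ribet's lemma \cite[Lemma 5.2.2]{Ribet} it is the whole product.
\end{proof}

\subsection{Proof of Theorem \ref{big:open}}

Take $F=k(s)$. If $h(s)\ge cd^\kappa$ with $c$ and $\kappa$ sufficiently large, part (1) of Theorem \ref{big:main} provides a large prime $\ell$ for which $H_\ell(s)$ is transitive on $\Omega_\ell$. By Lemma \ref{lem:transitive} there are elements
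\[
g_i\in\Pi_\ell\cap G_\ell(s),\qquad g_i\equiv\gamma_i\pmod\ell,\qquad 1\le i\le b.
\]

We may assume that $\ell>2r$. Since $(g_i-1)^r\equiv0$ mod $\ell$, the series $\log g_i$ converges, and all of its terms of index at least $r$ are divisible by $\ell$. Thus $\log g_i$ is an integral element of $\Lie(G_\ell(s))$ congruent to $\log\gamma_i$ mod $\ell$.

The brackets $[\log\gamma_i,\log\gamma_j]$ span $\Lie(G)$. For large $\ell$, some $\dim G$ of them remain linearly independent mod $\ell$. The corresponding brackets $[\log g_i,\log g_j]$ are then linearly independent elements of $\Lie(G_\ell(s))$. They lie in $\Lie(G)_{\Q_\ell}$, because $\Pi_\ell$ is contained in an algebraic group whose derived Lie algebra is $\Lie(G)$. Hence $G_{\Q_\ell}\subset G_\ell(s)$. \qed

\begin{remark}
Transvections are excluded for a reason. In that case $\Omega_\ell$ is the set of lines in $\F_\ell^{2g}$, on which $\mathrm{SL}_2(\F_{\ell^g})$ acts transitively. Theorem \ref{big:main} cannot detect real multiplication by a field in which all small primes are inert.
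\end{remark}

\subsection{Proof of Theorem \ref{big:shimura}}
\label{ss:consequences}

Passing to a fixed finite cover of $U$ changes heights and degrees by bounded factors, and so we may use Remark \ref{rem:cover} freely.

In case (1), let $G$ be the adjoint group of the Shimura datum, and let $L$ be the local system attached to a lattice in $\Lie(G)$. The group $G$ has real rank at least $2$. Under this hypothesis Klevdal and Patrikis \cite{KP} show that a geometrically connected component of $S$ has a model $\mathcal S$ over some $\co_k[1/N]$, with $N$ independent of $\ell$, such that the canonical $G(\Q_\ell)$-local system extends to $\mathcal S[1/\ell]$. Thus $L$ pulls back to an arithmetic local system on $U$, with $\Pi_\ell\subset G(\Q_\ell)$.

The curve is Hodge generic and nonconstant, so its monodromy is Zariski dense in $G$ by the normality theorem of Andr\'e \cite{And92}. At a point of $C$ mapping to the boundary, the local monodromy is unipotent because the level is neat. It is nontrivial, for otherwise the map to $S$ would extend across that point. Theorem \ref{big:open} now gives $G_\ell(s)=G_{\Q_\ell}$ for some $\ell$. The identity component of $G_\ell(s)$ is contained in the Mumford--Tate group of $s$, by \cite{UY}, and so $s$ is Hodge generic.

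In case (2), take $L$ to be the homology of $A$. After passing to a finite cover, the local monodromy $\gamma$ at the given point is unipotent, and the rank of $\gamma-1$ is the toric rank. Thus $\gamma$ is not a transvection, and Theorem \ref{big:open} gives $G_\ell(s)\supset\Sp_{2g}$ for some $\ell$. The multiplier is the cyclotomic character, so $G_\ell(s)=\GSp_{2g}$. The Mumford--Tate group of $A_s$ is then also $\GSp_{2g}$, and the Mumford--Tate conjecture holds for $A_s$ at $\ell$. By \cite[Theorem 4.3]{LP} it holds at every prime. \qed

\section{Orthogonal Shimura varieties}
\label{s:orthogonal}

In this section $(V,Q)$ is a rational quadratic space of signature $(n,2)$ with $n\ge4$. Let $V_\Z\subset V$ be an integral lattice, and let $\Sh$ be the associated GSpin Shimura variety at a neat level, as in \cite{HMP}. It carries the Kuga--Satake abelian scheme $A$, with Tate modules $\bm H_\ell$, and lisse sheaves
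\[
\bm V_\ell\subset\underline{\End}(\bm H_\ell).
\]
These extend to the integral model away from $\ell$ and a fixed finite set of primes \cite[\S6.4]{HMP}. A complex point lies on a special divisor if and only if its Hodge structure on $V$ has a nonzero rational vector of type $(0,0)$.

Fix a morphism $U\to\Sh$ with Hodge generic image, and a point $P\in C(k)$ mapping to the Baily--Borel boundary. As in \S\ref{ss:consequences}, after passing to a finite cover, the arithmetic local system defined by $V_\Z$ satisfies Hypothesis \ref{hyp} with $G=\SO(V)$. We make this replacement in the proofs below.

\subsection{Invariant vectors}

\begin{lemma}\label{lem:vector}
For large $\ell$, a subgroup of $\bar\Pi_\ell$ that fixes a nonzero vector $x\in V_\Z/\ell V_\Z$ is intransitive on $\Omega_\ell$.
\end{lemma}

\begin{proof}
Let $I$ be the image of the highest nonzero power of $\gamma-1$. It is a nonzero totally isotropic subspace of $V$, and so has dimension $1$ or $2$. For large $\ell$ its reduction $\bar I$ depends only on the group generated by $\gamma$ mod $\ell$. It suffices to show that some, but not all, $\bar\Gamma_\ell$-translates of $\bar I$ are orthogonal to $x$.

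The translates span $V_\Z/\ell V_\Z$, so they are not all orthogonal to $x$. On the other hand, $\bar I^\perp/\bar I$ is nondegenerate of dimension at least $2$, and $\bar I$ contains nonzero isotropic vectors. Hence $\bar I^\perp$ contains a nonzero vector of norm $Q(x)$. The image $\bar\Gamma_\ell$ of the spin group is transitive on nonzero vectors of a given norm, and so some translate of $\bar I$ is orthogonal to $x$.
\end{proof}

\begin{remark}\label{rem:special}
Suppose that $s$ lies on a special divisor. The Galois group acts on the lattice of special endomorphisms of $A_s$ through a finite group of bounded order. Over an extension of $k(s)$ of bounded degree, $G_\ell(s)$ therefore fixes a primitive vector of $\bm V_{\ell,\bar s}$ for every $\ell$. Lemma \ref{lem:vector} and part (1) of Theorem \ref{big:main} then give $h(s)\ll[k(s):\Q]^\kappa$, independently of the special divisor.
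\end{remark}

\begin{theorem}\label{thm:torsion}
For every $d$ there is a constant $c_d$ with the following property. If $[F:\Q]\le d$ and $s\in U(F)$ lies on no special divisor, then there are at most $c_d(1+w(s))$ primes $\ell$ for which
\[
(\bm V_{\ell,\bar s}/\ell\bm V_{\ell,\bar s})^{\Gal(\bar F/F)}\ne0.
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:vector} and part (2) of Theorem \ref{big:main}, there are $O(d+w(s))$ such primes up to $h(s)^\delta$.

For the larger primes we use a theorem of Masser and W\"ustholz \cite{MW}. It provides a positive integer $M$, bounded polynomially in the Faltings height of $A_s$ with constants depending on $d$ and $\dim A$, that kills the cokernel of
\[
\End_F(A_s)\to\End(A_s[m])^{\Gal(\bar F/F)}
\]
for every $m\ge1$. The Faltings height of $A_s$ is $O(h(s))$. Hence the number of prime divisors of $M$ exceeding $h(s)^\delta$ is bounded in terms of $d$.

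It remains to show that every large prime $\ell$ in question divides $M$. Write $H$ for the rational homology of $A$, and fix a GSpin-equivariant projection $\pi:\End(H)\to V$. It is a morphism of variations of Hodge structure, and is $\ell$-integral for large $\ell$. Suppose that $\ell\nmid M$, and that $x\ne0$ is an invariant vector mod $\ell$. Then $x$ is the reduction of an endomorphism $\alpha$ of $A_s$. The vector $\pi(\alpha)\in V$ has type $(0,0)$, and is nonzero because it reduces to $x$. This puts $s$ on a special divisor, contrary to hypothesis.
\end{proof}

\subsection{Proof of Theorem \ref{big:brauer}}

Let $V_\Z$ be the lattice $T$ with its form negated. There is a finite \'etale cover $U'\to U$, over a number field, with a period map $U'\to\Sh$ under which $\bm V_\ell$ pulls back to the sheaf $T\otimes\Z_\ell(1)$ for all $\ell$; see \cite[\S5]{MP}. The hypotheses say that its image is Hodge generic, and that a point $P$ above $\infty$ maps to the boundary.

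An integer $a\in U(\Q)$ lifts to a point $s\in U'(F)$ with $[F:\Q]$ bounded. As $a$ does not reduce to $\infty$ modulo any prime, $w(s)$ is bounded as well.

By Remark \ref{rem:special} and Northcott's theorem, only finitely many of these points lie on special divisors. For each of them the group in question is finite by \cite{SZ}. For the remaining $a$, the transcendental lattice of $X_a$ is $T$. The Kummer sequence then gives a Galois-equivariant isomorphism
\[
\Br(X_{a,\bar\Q})[\ell]\cong\bm V_{\ell,\bar s}/\ell\bm V_{\ell,\bar s}
\]
for every $\ell$ not dividing the discriminant of $T$. The claim follows from Theorem \ref{thm:torsion}. \qed

\end{document}
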